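\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{asu}{Assumption}
\numberwithin{equation}{section}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cI}{\mathcal I}
\newcommand{\fm}{\mathfrak m}

\begin{document}

\title{Nonlinear stability of the transonic Bondi and Michel accretion flows with spherical symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
In this paper, we prove that Bondi's transonic accretion flow is nonlinearly asymptotically stable under spherically symmetric perturbations, for all adiabatic exponents $1\le\gamma<5/3$. Every perturbation that is small in a weighted BV norm generates a global entropy solution, which may contain shocks and converges to the steady flow in total variation. The same holds for Michel's accretion onto a Schwarzschild black hole with a linear pressure law. The proof uses gradient variables related to the rarefaction and compression characters of Chen, El-Katri, Hu and Shen.
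\end{abstract}

2020 \textit{Mathematics Subject Classification:} 35L65, 35B35, 76H05, 85A30.

\section{Introduction}

We study the large time behavior of a gas falling onto a central mass $M>0$. With spherical symmetry and unit gravitational constant, the flow obeys
\begin{align}
(r^2\rho)_t+(r^2\rho u)_r&=0,\label{E1}\\
(r^2\rho u)_t+(r^2\rho u^2)_r+r^2p_r&=-M\rho,\label{E2}\\
p&=K\rho^\gamma.\label{E3}
\end{align}
Here $\rho,u,p$ are the density, radial velocity and pressure, and $1\le\gamma<5/3$. We write $h=\sqrt{p_\rho}$, $c_1=u-h$, $c_2=u+h$ and $\partial_i=\partial_t+c_i\partial_r$.

In 1952, Bondi \cite{Bondi} found the steady solution $(\bar\rho,\bar u)$ which is at rest at infinity and falls inward supersonically inside a sonic radius $r_s$. Michel \cite{Michel} found its counterpart on a Schwarzschild black hole. These flows are the basic models of accretion in astrophysics, and the question of their stability goes back to Bondi's paper.

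Linear stability was shown by Garlick \cite{Garlick}, by Petterson, Silk and Ostriker \cite{PSO}, and by Moncrief \cite{Moncrief}, who derived a wave equation for the perturbed velocity potential. The nonlinear problem has been studied by formal expansions \cite{SR} and numerically \cite{Keto,MM}. LeFloch and Xiang \cite{LX} developed an existence theory for BV flows with a linear pressure law outside a Schwarzschild horizon, and considered perturbations of steady shocks. To our knowledge, no proof has been given that a perturbed Bondi or Michel flow returns to the steady state, even with spherical symmetry.

Such a proof should allow for shocks, since even small smooth perturbations of a constant state break down; see Sideris \cite{Sideris} and the recent work of Klainerman, Wang, Yang and Yu \cite{KWYY}. Glimm's theory \cite{Glimm} was extended to balance laws by Liu \cite{Liu}, for sources of small $L^1$ norm and nonzero characteristic speeds, and by Dafermos and Hsiao \cite{DH}, for dissipative sources. Accretion satisfies none of these conditions. The steady flow has large variation, $\bar c_2$ vanishes at $r_s$, and the geometric coefficient $2/r$ is not integrable.

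More is known about transonic flows in nozzles. We refer to \cite{CS,Tsuge} for existence by compensated compactness, to \cite{CHHQ} for a generalized Glimm scheme, and to \cite{RXX} for the stability of standing shocks. Very recently, Ohnawa and Suzuki \cite{OS} proved the asymptotic stability of steady nozzle flows, including those which pass smoothly through the sonic state. In the accretion problem, the sonic point has to be treated together with an unbounded spherical far field and an arbitrary number of moving shocks.

Our method is related to an idea of Chen, El-Katri, Hu and Shen \cite{CEHS}: waves should be measured by differentiating, along characteristics, a quantity which is constant in steady flows. Their rarefaction and compression (R/C) characters
\begin{equation}\label{RC}
\alpha=-\frac{\partial_1(r^2\rho u)}{r^2\rho c_2},\qquad
\beta=-\frac{\partial_2(r^2\rho u)}{r^2\rho c_1}
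\end{equation}
satisfy homogeneous Riccati equations, which yield invariant domains for supersonic expanding waves. See \cite{CEHS2} for supersonic inward waves. In a subsonic region the two equations are coupled through coefficients of opposite signs and of size $1/r$, and at a sonic point \eqref{RC} is singular.

We multiply the perturbed velocity potential by the weight $r\sqrt{\bar\rho/\bar h}$, and then differentiate along characteristics. The gradients of the resulting variables resemble \eqref{RC} and also satisfy homogeneous equations. In addition, they are regular at $r_s$ and the $1/r$ coupling disappears. A weighted Glimm functional then takes the place of the invariant domains. Changing the unknown by an antiderivative in order to obtain BV bounds is a device used by Dafermos \cite{Daf95} for frictional damping. The damping we use at $r_s$ is the acoustic version of the red-shift effect \cite{DR}.

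Fix any radius $b\in(0,r_s)$ for the accretor. Both characteristic families leave the domain $r>b$ there, so no boundary condition is imposed. Fix also $0<\nu\le1/2$ and put
\[
\|V\|=\int_b^\infty r^{1+\nu}|dV|+\int_b^\infty r|V|\,dr.
\]

\begin{asu}\label{A1}
The initial data satisfy $\|(\rho_0-\bar\rho,\,u_0-\bar u)\|\le\ep$.
\end{asu}

For sufficiently small $\ep$, our results are the following.
\begin{itemize}
\item[1.] System \eqref{E1}--\eqref{E3} has a global entropy solution which stays within $C\ep/r$ of the Bondi flow. The total variation of the difference tends to zero, and the deviation of the accretion rate is integrable in time: Theorems \ref{main} and \ref{thmB}.
\item[2.] The same is true of the Michel flow with $p=\kappa^2\rho$, for every $0<\kappa<1$: Theorem \ref{thmM}.
\end{itemize}
No smallness of the steady flow and no spectral hypothesis is assumed. We do not treat nonspherical perturbations, self-gravity, or the uniqueness of entropy solutions.

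Section \ref{S2} derives the perturbation equations, and Section \ref{S3} introduces the modified characters. In Section \ref{S4} we bound their total strength up to a lower order term, which is estimated in Section \ref{S5}. The two bounds are combined in Section \ref{S6}. Section \ref{S7} deals with the black hole.

\section{The steady flow and its perturbations}\label{S2}

We say that a function has \emph{order} $k$ if, after division by $r^k$, it is a smooth function of $1/r\in[0,1/b]$ and of its other arguments. A prime denotes the derivative in $r$ with the other arguments fixed. It lowers the order by one, and by two if the order is $0$. Bars refer to the steady flow; in particular $\bar\partial_i=\partial_t+\bar c_i\partial_r$. The Bernoulli function is
\[
B=\frac{u^2}{2}+\int_{\rho_\infty}^\rho\frac{dp}{\rho}-\frac Mr.
\]
We first recall Bondi's construction, in order to record its regularity.

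\begin{lemma}\label{bondi}
For each $\rho_\infty>0$ there are $J>0$ and functions $\bar\rho>0$, $\bar u<0$ of order $0$ with $r^2\bar\rho\bar u=-J$, $\bar B=0$ and $\bar\rho(\infty)=\rho_\infty$, such that $\bar c_2$ vanishes only at $r_s=(5-3\gamma)M/(4h_\infty^2)$, and $\bar c_2'(r_s)>0$.
\end{lemma}

\begin{proof}
Let $\mathcal M=|u|/h$ and $\theta=2(\gamma-1)/(\gamma+1)<1/2$. For $\gamma>1$ and $\gamma=1$ respectively, the two steady relations reduce to
\begin{align*}
C_J\Big(\frac{\mathcal M^{2-\theta}}2+\frac{\mathcal M^{-\theta}}{\gamma-1}\Big)&=\frac{h_\infty^2r^{2\theta}}{\gamma-1}+Mr^{2\theta-1},\\
C_J+\frac{\mathcal M^2}2-\ln\mathcal M&=2\ln r+\frac{M}{h_\infty^2r}.
\end{align*}
Each side tends to $+\infty$ at both ends of $(0,\infty)$. Its only critical point is a nondegenerate minimum, at $\mathcal M=1$ or $r=r_s$. Choose $J$ so that the minima agree. Subtracting this value and taking signed square roots, we get a smooth solution with $\mathcal M'<0$, $\mathcal M(r_s)=1$ and $\mathcal M(\infty)=0$. This gives the claims on $\bar c_2=\bar h(1-\mathcal M)$, and $\bar B=0$ gives $\bar\rho\to\rho_\infty$. Smoothness at $1/r=0$ follows from the implicit function theorem applied to $B=0$ with $u=-J/(r^2\rho)$.
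\end{proof}

Introduce the variables
\begin{equation}\label{sv}
s=\bar h\,\frac{\rho-\bar\rho}{\bar\rho},\qquad v=\frac{\rho(u-\bar u)}{\bar\rho},\qquad \Omega=r\sqrt{\bar\rho/\bar h},
\end{equation}
and let $\Pi=p-\bar p-\bar h^2(\rho-\bar\rho)$. Since $(s,v)$ is affine in $(\rho,\rho u)$, the change of variables is legitimate for weak solutions. The steady equations are $M/r^2=-\bar u\bar u'-\bar p'/\bar\rho$ and $\bar u'=-\bar u(\bar\rho'/\bar\rho+2/r)$. Using them, \eqref{E1}--\eqref{E2} become
\begin{align}
(\Omega^2s)_t+\big(\Omega^2(\bar us+\bar hv)\big)_r&=0,\label{seq}\\
v_t+\Big(\bar uv+\bar hs+v(u-\bar u)+\frac{\Pi}{\bar\rho}\Big)_r&=-\Big(\frac{\bar\rho'}{\bar\rho}+\frac2r\Big)v(u-\bar u)-\frac{\bar\rho'}{\bar\rho^2}\Pi.\label{veq}
\end{align}
Hence $V=(V_1,V_2)=(v-s,v+s)$ solves a system of the form
\begin{equation}\label{sys}
\begin{gathered}
V_t+F(r,V)_r=G(r,V),\\
F_i=\bar c_iV_i+N_i(r,V),\qquad
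G_i=\frac{\Omega'}{\Omega}(\bar c_{3-i}V_{3-i}-\bar c_iV_i)+S_i(r,V).
\end{gathered}
\end{equation}
Here $N_1=N_2=v(u-\bar u)+\Pi/\bar\rho$, and $S_1=S_2$ is the right side of \eqref{veq}. For frozen $r$, the system $V_t+F(r,V)_x=0$ is the one-dimensional Euler system in affine coordinates. By Lemma \ref{bondi}, the following properties hold. They are all that the proof will use.

\begin{asu}\label{A2}
\begin{itemize}
\item[(a)] $\bar c_1,\bar c_2,\Omega/r,N$ have order $0$ and $S$ has order $-1$. Both $N$ and $S$ vanish to second order at $V=0$. The functions $\Omega/r$, $-\bar c_1$ and $\bar h=(\bar c_2-\bar c_1)/2$ have positive lower bounds.
\item[(b)] $\bar c_2$ has exactly one zero $r_s$, with $r_s>b$, $\bar c_2'(r_s)>0$ and $\bar c_2(\infty)>0$.
\item[(c)] For each $r\in[b,\infty]$ the frozen system is genuinely nonlinear near $V=0$.
\end{itemize}
\end{asu}

\begin{definition}
An entropy solution of \eqref{sys} is a function $V\in C_tL^1_{\rm loc}$, with values in a fixed small ball about $0$, such that
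\begin{equation}\label{ent}
\eta(r,V)_t+q(r,V)_r\le q'+\eta_V(G-F')
\end{equation}
in distributions, for all smooth $(\eta,q)$ with $\eta$ convex in $V$ and $q_V=\eta_VF_V$.
\end{definition}

The choices $\eta=\pm V_i$ give \eqref{sys}. For \eqref{E1}--\eqref{E3}, condition \eqref{ent} also contains the mechanical energy inequality.

In what follows, constants $C,c>0$ depend only on the system, $b$ and $\nu$. We shall choose $\delta$ small and then $\ep\ll\delta$.

\section{The modified R/C characters}\label{S3}

Write $v=(V_1+V_2)/2$, and let $F_0,N_0,S_0$ be the means of the two components of $F,N,S$. For $V$ vanishing at large $r$, define
\begin{equation}\label{pot}
\varphi=-\int_r^\infty v,\qquad \psi=\Omega\varphi,\qquad \vartheta=-\int_r^\infty S_0,
\end{equation}
\begin{equation}\label{Z}
Z=\Omega V+k\varphi,\qquad k=(k_1,k_2)=\frac{\Omega'}{\bar h}(\bar c_2,-\bar c_1),\qquad A=|Z|+|\varphi|.
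\end{equation}
We call $\partial_rZ_1$ and $\partial_rZ_2$ the modified R/C characters. Since $k_1+k_2=2\Omega'$, the map $V\mapsto Z$ is invertible, with inverse
\begin{equation}\label{inv}
\psi=-\frac12\int_r^\infty(Z_1+Z_2),\qquad \varphi=\frac\psi\Omega,\qquad V=\frac{Z-k\varphi}{\Omega}.
\end{equation}
Moreover,
\begin{equation}\label{sharp}
V_r=\Omega^{-1}Z_r+V^\sharp,\qquad V^\sharp=-\Omega^{-1}(\Omega'V+k'\varphi+kv).
\end{equation}
Both $rV$ and $r^2V^\sharp$ are linear in $(Z,\varphi)$ with coefficients of order $0$. Finally, set
\begin{equation}\label{Hdef}
\begin{gathered}
f=-\frac{\bar c_1\bar c_2}{\bar h},\qquad P=\frac{(f\Omega')'}{\Omega},\\
H(r,Z,\varphi,\vartheta)=\Omega(G-F'-F_VV^\sharp)+k(\vartheta-F_0).
\end{gathered}
\end{equation}
As $f\Omega'$ has order $0$, the function $P$ has order $-3$.

\begin{lemma}\label{eqs}
A weak solution of \eqref{sys} which vanishes for large $r$ satisfies $\varphi_t=\vartheta-F_0$ and
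\begin{align}
\bar\partial_2\psi&=\bar hZ_1+\Omega(\vartheta-N_0),\label{psieq}\\
\partial_tZ_i+(\bar c_iZ_i)_r&=(-1)^iP\psi-\Omega(N_i)_r+\Omega S_i+k_i(\vartheta-N_0).\label{Zeq}
\end{align}
If it is smooth, then $Z_t+F_VZ_r=H$. Furthermore,
\begin{equation}\label{H}
H_i=-\bar c_i'Z_i+(-1)^iP\Omega\varphi+k_i\vartheta+\widetilde H_i(r,Z,\varphi),
\end{equation}
where $\widetilde H$ has order $-2$ and vanishes to second order at $(Z,\varphi)=0$.
\end{lemma}

\begin{proof}
The mean of the two equations is $v_t+(F_0)_r=S_0$, so $\varphi_t=\vartheta-F_0$. Therefore
\[
\bar\partial_i\varphi=(-1)^i\bar hV_{3-i}+\vartheta-N_0,
\]
and the case $i=2$ gives \eqref{psieq}. Next,
\begin{align*}
(\Omega V_i)_t+(\bar c_i\Omega V_i)_r&=\Omega'\bar c_{3-i}V_{3-i}+\Omega S_i-\Omega(N_i)_r,\\
(k_i\varphi)_t+(\bar c_ik_i\varphi)_r&=(\bar c_ik_i)'\varphi+k_i\bar\partial_i\varphi.
\end{align*}
We have $(-1)^i\bar hk_i=-\Omega'\bar c_{3-i}$ and $\bar c_ik_i=(-1)^if\Omega'$. So the terms in $V_{3-i}$ cancel in the sum, which is \eqref{Zeq}. The equation for smooth solutions follows from \eqref{sharp}. The same cancellation in \eqref{Hdef} gives \eqref{H} with $\widetilde H=\Omega(S-N'-N_VV^\sharp)-kN_0$. This has the stated order because $V$ and $V^\sharp$ have orders $-1$ and $-2$ as functions of $(r,Z,\varphi)$.
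\end{proof}

\begin{remark}
For smooth solutions of \eqref{E1}--\eqref{E3}, the characters \eqref{RC} satisfy $hc_2\alpha=-\partial_1B$ and $hc_1\beta=\partial_2B$. To first order in the perturbation,
\[
\bar h\,\partial_tZ_2=\bar\partial_1(\Omega B),\qquad \bar h\,\partial_tZ_1=-\bar\partial_2(\Omega B).
\]
Thus $\partial_rZ_2$ and $\partial_rZ_1$ are $\Omega\alpha$ and $\Omega\beta$, corrected by undifferentiated terms. The gain is that $Z_{3-i}$ is absent from the linear part of $H_i$.
\end{remark}

Until Section \ref{S6}, the initial value $V^{\rm in}$ has bounded support and $\|V^{\rm in}\|\le\ep$. From \eqref{pot}--\eqref{Z},
\begin{equation}\label{data}
\sup|\psi^{\rm in}|+\int|Z^{\rm in}|\,dr+\int r^\nu|dZ^{\rm in}|\le C\ep.
\end{equation}

\section{A weighted Glimm functional}\label{S4}

\subsection{The approximate solutions}

We recall the theory of Lax and Glimm for the frozen systems; see \cite{Glimm} and \cite[Chapters 8, 9]{Daf}. Two small states $V^\pm$ are joined by a 1-wave and a 2-wave, each a shock or a rarefaction, and this solution satisfies every convex entropy inequality. Let $\Lambda$ exceed all wave speeds in absolute value. Measure an $i$-wave by the increment of $V_i$ across it. The wave curves are $C^{2,1}$, jointly with the parameter $1/r$. So the pair of strengths is
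\[
\Xi(1/r,V^-,V^+)(V^+-V^-),\qquad \Xi\in C^{1,1},\quad \Xi(1/r,0,0)={\rm Id}.
\]
If the strengths from $V^-$ to $V^m$ are $a^-$, and those from $V^m$ to $V^+$ are $a^+$, then the strengths from $V^-$ to $V^+$ are $a^-+a^++O(I(a^-,a^+))$. Here $I(a^-,a^+)$ is $|a_2^-a_1^+|$ plus the products $|a_i^-a_i^+|$ in which at least one wave is a shock. The function $I$ is subadditive and positively homogeneous in each argument.

Given parameters $(r,\varphi)$ and states $Z^\pm$, we put $V^\pm=(Z^\pm-k\varphi)/\Omega$ and multiply the strengths by $\Omega$. The rescaled strengths are $\sigma=\Xi\,(Z^+-Z^-)$. Regard $\Xi$ as a function of $(r,\varphi,Z^\pm)$. For $|Z^\pm|+|\varphi|\le C\delta$,
\begin{equation}\label{Xi}
|\Xi-{\rm Id}|\le C\delta r^{-1},\qquad |\Xi_\varphi|+|\Xi_{Z^\pm}|\le Cr^{-1},\qquad |\Xi'|\le C\delta r^{-2}.
\end{equation}
The interaction error for rescaled strengths is $O(r^{-1}I)$.

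Let $0<\ell\le\delta$, $r_j=b+j\ell$, $\Delta t=\ell/(2\Lambda)$, and let $\xi_n$ be independent and uniformly distributed on $(-\Lambda,\Lambda)$. We construct functions $Z^n$, equal to $Z^n_j$ on $[r_j,r_{j+1})$, starting from $Z^0_j=Z^{\rm in}(r_j+)$. Given $Z^n$, define $\varphi^n,V^n,\vartheta^n,A^n$ by \eqref{pot}--\eqref{inv}. For $j\ge1$, let $R_j(\xi)$ be the self-similar solution from $Z^n_{j-1}$ to $Z^n_j$ with parameters $(r_j,\varphi^n(r_j))$, written in the variable $Z$. Let $\sigma^n_j=(\sigma^n_{1,j},\sigma^n_{2,j})$ be its strengths, and put $R_0\equiv Z^n_0$. Set
\begin{equation}\label{scheme}
\widetilde Z_j=\begin{cases}R_j(\xi_n),&\xi_n>0,\\ R_{j+1}(\xi_n),&\xi_n<0,\end{cases}
\qquad
Z^{n+1}_j=\widetilde Z_j+\Delta t\,H\big(r_j,\widetilde Z_j,\varphi^n(r_j),\vartheta^n(r_j)\big).
\end{equation}
We stop at the first index $n_*\le\infty$ for which
\begin{equation}\label{stop}
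\TV Z^{n}+\sup|\varphi^{n}|>\delta,
\end{equation}
and keep $Z^n=Z^{n_*}$ afterwards.

The support grows by at most one cell in each step. For $n<n_*$ we have $A^n\le\delta$, hence $|\vartheta^n|+|H|\le C\delta r^{-2}$. With \eqref{inv}, this gives
\begin{equation}\label{lip}
\|Z^{n+1}-Z^n\|_{L^1}\le C\delta\ell,\qquad |\varphi^{n+1}-\varphi^n|\le C\delta\ell r^{-1},\qquad \TV Z^{n+1}\le C\delta.
\end{equation}

The sampling has the following effect. If $\xi_n>0$, the waves, or parts of rarefactions, with speed greater than $\xi_n$ move one node to the right. If $\xi_n<0$, those with speed less than $\xi_n$ move one node to the left. All others stay. Thus the jump from $\widetilde Z_{j-1}$ to $\widetilde Z_j$ consists of the right part of one fan, with strengths $a_j^-$, followed by the left part of the next fan, with strengths $a_j^+$. Waves arriving at $r_0$ leave the domain; we record them as $a_0^+$ and put $a_0^-=0$. Define
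\[
I_j=I(a_j^-,a_j^+),\qquad \cI_n=\sum_jI_j,\qquad L_n=\int_b^\infty r^{-1-\nu}A^n\,dr.
\]

\begin{lemma}\label{local}
For $n<n_*$ and $j\ge1$,
\begin{equation}\label{loc}
\begin{split}
\sigma^{n+1}_{i,j}={}&\big(1-\Delta t\,\bar c_i'(r_j)\big)(a^-_{i,j}+a^+_{i,j})\\
&+O\big(r_j^{-1}I_j+\delta\ell r_j^{-2}(|a_j^-|+|a_j^+|)+\ell^2\Theta_j\big),
\end{split}
\end{equation}
where $\Theta_j\ge0$ and $\ell\sum_jr_j^\nu\Theta_j\le CL_n$.
\end{lemma}

\begin{proof}
Recompute $a_j^\pm$ for the same states $Z$, but with parameters $(r_j,\varphi^{n+1}(r_j))$. The parameter $r$ changes by at most $\ell$. By \eqref{lip} and $|\varphi^n_r|\le C\delta/r$, the parameter $\varphi$ changes by $O(\delta\ell/r_j)$. So \eqref{Xi} shows that $a_j^\pm$ changes by $O(\delta\ell r_j^{-2}|a_j^\pm|)$. With these parameters, the strengths from $\widetilde Z_{j-1}$ to $\widetilde Z_j$ are therefore
\[
\widetilde\sigma_j=a_j^-+a_j^++O\big(r_j^{-1}I_j+\delta\ell r_j^{-2}(|a_j^-|+|a_j^+|)\big).
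\]

Let $\Theta_j$ be the supremum of $r^{-3}A^n+r^{-2}|\vartheta^n|$ over $|r-r_j|\le2\ell$. By \eqref{H},
\begin{gather*}
H_Z=-{\rm diag}(\bar c_i')+O(\delta r^{-2}),\qquad |H'|\le C(r^{-3}A+r^{-2}|\vartheta|),\\
|H_\varphi|\le Cr^{-2},\qquad |H_\vartheta|\le C.
\end{gather*}
Also $|\varphi^n_r|\le Cr^{-1}A^n$ and $|\vartheta^n_r|\le Cr^{-3}A^n$. Hence
\[
Z_j^{n+1}-Z_{j-1}^{n+1}=\big({\rm Id}-\Delta t\,{\rm diag}(\bar c_i')+O(\delta\ell r_j^{-2})\big)(\widetilde Z_j-\widetilde Z_{j-1})+O(\ell^2\Theta_j).
\]
The source step changes $\Xi$ by $O(\delta\ell r_j^{-3})$, and the commutator of $\Xi$ with $\Delta t\,{\rm diag}(\bar c_i')$ has the same size. This proves \eqref{loc}.

On each cell, $\ell\sup A^n\le C\int A^n$, because $Z^n$ is constant and $|\varphi^n_r|\le CA^n$. Moreover $\sup|\vartheta^n|\le CL_n$, and $r^{\nu-2}$ is integrable. The bound on $\Theta_j$ follows.
\end{proof}

\subsection{The estimate on total strength}

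We use the weights
\begin{equation}\label{weights}
\omega_1=-\bar c_1r^\nu,\qquad \omega_2=\frac{\bar c_2\,r^\nu}{r^\nu-r_s^\nu},\qquad d_1=r^{\nu-1},\qquad d_2=r^{-1-\nu}.
\end{equation}
Since $r_s$ is a simple zero of $\bar c_2$, the function $\omega_2$ is smooth and lies between two positive constants. From $\bar c\omega'-\bar c'\omega=\bar c^2(\omega/\bar c)'$ we find
\begin{equation}\label{diss}
\bar c_1\omega_1'-\bar c_1'\omega_1=-\nu\bar c_1^2d_1,\qquad
\bar c_2\omega_2'-\bar c_2'\omega_2=-\nu r_s^\nu\omega_2^2d_2.
\end{equation}
Since $\nu\le1/2$, we also have
\begin{equation}\label{wb}
|\omega_i'|+|\omega_i''|\le Cd_i,\qquad r^{-1}\omega_i\le C,\qquad r^{-2}\omega_i\le C\min(d_1,d_2).
\end{equation}
Define
\[
\cV_n=\sum_{i,j}\omega_i(r_j)|\sigma^n_{i,j}|,\qquad D_n=\sum_{i,j}d_i(r_j)|\sigma^n_{i,j}|,\qquad Q_n=\sum_{j<j'}I(\sigma^n_j,\sigma^n_{j'}).
\]
By \eqref{Xi}, $r^{-1}d_1\le Cd_2$ and $d_2\le Cd_1$,
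\begin{equation}\label{comp}
\TV Z^n\le C\cV_n,\qquad \sum_i\int d_i\,|dZ_i^n|\le CD_n.
\end{equation}

\begin{lemma}\label{glimm}
If $\delta$ is small, there is a martingale $X_n$, with $X_0=0$ and increments $O(\ell)$, such that for $n\le n_*$
\begin{equation}\label{G1}
\cV_n+\sum_{m<n}(\Delta t\,D_m+\cI_m)\le C\Big(\ep+\sum_{m<n}\Delta t\,L_m+|X_n|\Big).
\end{equation}
Moreover, for $n<n_*$,
\begin{equation}\label{G2}
D_{n+1}\le D_n+C\big(\Delta t(D_n+L_n)+\cI_n\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $n<n_*$, and let
\[
\mathcal T_n=\sum_i\sum_{j\ge0}\omega_i(r_j)(|a^-_{i,j}|+|a^+_{i,j}|)-\cV_n
\]
be the change caused by moving the waves. By \eqref{wb}, $|\mathcal T_n|\le C\ell D_n\le C\ell$. A wave element of speed $\lambda$ moves by $\ell\,{\rm sign}\lambda$ with probability $|\lambda|\Delta t/\ell$, and $\lambda=\bar c_i(r_j)+O(\delta)$. So the mean over $\xi_n$ is
\[
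\mathbb E_n\mathcal T_n=\Delta t\sum_{i,j}(\bar c_i\omega_i')(r_j)|\sigma^n_{i,j}|+O(\delta\,\Delta t\,D_n).
\]
Take absolute values in \eqref{loc}, multiply by $\omega_i(r_j)$ and sum. In the term containing $\bar c_i'\omega_i$, each wave may be returned to its old node at a total cost $O(\ell^2D_n)$. By \eqref{diss} and \eqref{wb}, for small $\delta$,
\begin{equation}\label{Vn}
\cV_{n+1}-\cV_n\le-c\,\Delta t\,D_n+C\cI_n+C\Delta t\,L_n+(\mathcal T_n-\mathbb E_n\mathcal T_n).
\end{equation}

Splitting the fans does not change $Q_n$, because two parts of one fan do not approach. Replacing each pair $a_j^-,a_j^+$ by its sum lowers $Q_n$ by at least $\cI_n$, by subadditivity. Also \eqref{loc} gives
\[
\sum_{j\ge1}|\sigma_j^{n+1}-a_j^--a_j^+|\le C\big(\cI_n+\Delta t(D_n+L_n)\big).
\]
The total strength is $O(\delta)$, so
\[
Q_{n+1}-Q_n\le-\cI_n+C\delta\big(\cI_n+\Delta t(D_n+L_n)\big).
\]
Add a large fixed multiple of this inequality to \eqref{Vn}, take $\delta$ small, and sum in time. Since $\cV_0+Q_0\le C\ep$ by \eqref{data}, we get \eqref{G1} with $X_n=\sum_{m<\min(n,n_*)}(\mathcal T_m-\mathbb E_m\mathcal T_m)$. Summing \eqref{loc} with the weights $d_i$, and using $|d_i'|\le Cd_i$, gives \eqref{G2}.
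\end{proof}

\subsection{Passage to the limit}

Let $Z^\ell(t)=Z^n$ for $n\Delta t\le t<(n+1)\Delta t$.

\begin{lemma}\label{limit}
There are a choice of $(\xi_n)$ and a sequence $\ell\to0$ along which $n_*\Delta t\to T_*\in[0,\infty]$, while $X_n\to0$ and $Z^\ell(t)\to Z(t)$ in $L^1$, both uniformly on bounded time intervals. The function $V$ given by \eqref{inv} is an entropy solution on $[0,T_*)$ with initial value $V^{\rm in}$.
\end{lemma}

\begin{proof}
Take a pair $(\eta,q)$ as in \eqref{ent} and a test function $\phi\ge0$ supported in $\{r>b,\,t>0\}$. In this proof constants may depend on them. Let $\eta_j^n(Z),q_j^n(Z)$ be the values of $\eta,q$ at $r=r_j$ and $V=(Z-k\varphi^n)/\Omega$. Put $\phi_j^n=\phi(r_j,n\Delta t)$ and $\mathcal J_n(Z)=\ell\sum_j\phi_j^n\eta_j^n(Z_j)$.

Let $n<n_*$. The difference $\mathcal J_n(\widetilde Z)-\mathcal J_n(Z^n)$ is $O(\ell)$. When $\xi_n<0$, we may replace $\phi^n_j\eta^n_j$ by $\phi^n_{j+1}\eta^n_{j+1}$ in this difference, at a cost $O(\ell^2)$. The entropy inequality for $R_j$ reads
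\[
\int_{-\Lambda}^\Lambda\eta_j^n(R_j(\xi))\,d\xi\le\Lambda\big(\eta^n_j(Z^n_{j-1})+\eta^n_j(Z^n_j)\big)-q^n_j(Z^n_j)+q^n_j(Z^n_{j-1}).
\]
Inside the cells, $V^n_r=V^\sharp$. An integration by parts therefore gives
\begin{align*}
\mathbb E_n\mathcal J_n(\widetilde Z)-\mathcal J_n(Z^n)&\le-\Delta t\sum_j\phi_j^n\big(q_j^n(Z_j^n)-q_j^n(Z_{j-1}^n)\big)+O(\ell^2)\\
&=\Delta t\int\big(\phi_rq+\phi(q'+q_VV^\sharp)\big)dr+O(\ell^2),
\end{align*}
with the integrand evaluated at level $n$. By Taylor's formula,
\[
\mathcal J_{n+1}(Z^{n+1})-\mathcal J_n(\widetilde Z)=\Delta t\int\Big(\phi_t\eta+\frac{\phi\,\eta_V}{\Omega}\Big(H-k\frac{\varphi^{n+1}-\varphi^n}{\Delta t}\Big)\Big)dr+O(\ell^2).
\]
Here we used $\|\widetilde Z-Z^n\|_{L^1}\le C\ell$, and the fact that the integrand has bounded variation by \eqref{lip}.

The terms $\mathcal J_n(\widetilde Z)-\mathbb E_n\mathcal J_n(\widetilde Z)$, stopped at $n_*$, sum to a martingale with increments $O(\ell)$. By Doob's inequality, the maximum of such a martingale up to time $T$ has second moment $O(\ell T)$. Along $\ell=2^{-m}$ it therefore tends to zero almost surely. Fix $(\xi_n)$ for which this holds for $X_n$, for a countable dense family of $(\eta,q,\phi)$, and for all integers $T$.

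By \eqref{lip} and Helly's theorem, a subsequence converges as stated. Then $\varphi^n$ and $\vartheta^n$ converge locally uniformly, and the difference quotients of $\varphi^n$ converge weak-$*$ to $\varphi_t$. Summing over $n$ and inserting \eqref{Hdef}, we obtain for $0<t<T_*$
\[
\eta_t+q_r\le q'+\eta_V(G-F'-\Omega^{-1}k\mathcal R),\qquad \mathcal R=\varphi_t+F_0-\vartheta.
\]
For $\eta=\pm v$ this says that $\mathcal R_r=v_t+(F_0)_r-S_0=-\Omega'\mathcal R/\Omega$. So $\Omega\mathcal R$ is independent of $r$. It vanishes for large $r$, hence $\mathcal R=0$ and \eqref{ent} holds.
\end{proof}

\section{Integrated decay}\label{S5}

It remains to bound the sum of the $L_m$ in \eqref{G1}. Its coefficient is not small, so we need a global estimate for the acoustic wave operator
\[
\mathcal W\phi=\partial_t\big(\bar h^{-1}\bar\partial_2\phi\big)+\partial_r\big(\bar c_1\bar h^{-1}\bar\partial_2\phi\big)+P\phi.
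\]
We use Jost solutions with values in a Wiener algebra, a method from one-dimensional scattering theory \cite{DT,EKMT}.

\begin{lemma}\label{linear}
Let $\phi$ be locally integrable on $\{r>r_s,\ t<T\}$ and vanish for $t<0$. If $\mathcal W\phi=\mu$ is a measure of finite total mass $\|\mu\|_1$, then for almost every $r>r_s$
\[
\int_0^T|\phi(r,t)|\,dt\le C\big(r+|\ln(r-r_s)|\big)\|\mu\|_1.
\]
\end{lemma}

\begin{proof}
Introduce the coordinates
\[
x=\int_{r_s+1}^r\frac{dr}f\in\mathbb R,\qquad \tau=t-\frac12\int_{r_s+1}^r\Big(\frac1{\bar c_1}+\frac1{\bar c_2}\Big)dr.
\]
Then $1+|x|\le C(r+|\ln(r-r_s)|)$, $dr\,dt=f\,dx\,d\tau$, and $\bar\partial_i=(\bar c_i/f)(\partial_x+(-1)^i\partial_\tau)$. It follows that
\[
f\mathcal W=\partial_\tau^2-\partial_x^2+U,\qquad U=fP=\frac{\Omega_{xx}}\Omega,\qquad \int(1+|x|)|U|\,dx<\infty.
\]

Let $\mathcal A$ be the Banach algebra of functions $a(\zeta)=a_\infty+\int_0^\infty e^{-\zeta\tau}\check a(\tau)\,d\tau$ on ${\rm Re}\,\zeta\ge0$, with norm $|a_\infty|+\|\check a\|_{L^1}$. By the theorem of Paley and Wiener \cite{PW}, $a$ is invertible in $\mathcal A$ if $a_\infty\ne0$ and $a$ has no zero in ${\rm Re}\,\zeta\ge0$.

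The equation $g_{xx}=(U+\zeta^2)g$ has the solutions $g_\pm=e^{\mp\zeta x}m_\pm$, where
\[
m_\pm(x)=1\pm\int_x^{\pm\infty}\frac{1-e^{-2\zeta|y-x|}}{2\zeta}\,U(y)m_\pm(y)\,dy.
\]
The fraction has norm $|y-x|$ in $\mathcal A$. With $x^\pm=\max(\pm x,0)$, we have $y-x\le(1+x^-)(1+y^+)$. So Volterra iteration converges in $\mathcal A$, and
\begin{equation}\label{jost}
\|m_\pm(x)\|_{\mathcal A}\le C(1+x^\mp).
\end{equation}
The functions $m_\pm$ have constant term $1$. Their derivatives
\[
\partial_xm_\pm=-\int_x^{\pm\infty}e^{-2\zeta|y-x|}Um_\pm\,dy
\]
lie in $\mathcal A$ and have constant term $0$. Consider the Wronskian
\[
W=g_+\partial_xg_--g_-\partial_xg_+=2\zeta m_+m_-+m_+\partial_xm_--m_-\partial_xm_+.
\]
Then $W/(1+\zeta)\in\mathcal A$, with constant term $2$.

We claim that $W$ has no zero in ${\rm Re}\,\zeta\ge0$. At a zero, $g_+$ and $g_-$ would be proportional.
\begin{itemize}
\item If ${\rm Re}\,\zeta>0$, then $g_+$ decays exponentially at both ends. Since $U=\Omega_{xx}/\Omega$, we get $\zeta^2\int|g_+|^2+\int\Omega^2|(g_+/\Omega)_x|^2=0$. This forces $\zeta^2\le0$, which is impossible.
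\item If $\zeta=i\lambda\ne0$, the constants ${\rm Im}(\overline{g_\pm}\,\partial_xg_\pm)=\mp\lambda$ have opposite signs, which excludes proportionality.
\item If $\zeta=0$, then $\Omega$ is a solution, and its Wronskian with $g_-$ vanishes at $x=-\infty$. So $g_-=\Omega/\Omega(r_s)$ is unbounded as $x\to+\infty$, whereas $g_+\to1$.
\end{itemize}
Hence $1/W=(1+\zeta)^{-1}\cdot(1+\zeta)/W$ lies in $\mathcal A$ and has constant term $0$. The Green function
\[
e^{-\zeta|x-y|}\,m_-(\min(x,y))\,m_+(\max(x,y))/W
\]
is thus the Laplace transform of a fundamental solution $\mathcal K(\tau,x,y)$ supported in $\tau\ge|x-y|$. By \eqref{jost}, $\int|\mathcal K|\,d\tau\le C(1+|x|)$ uniformly in $y$. Therefore $\int\mathcal K(\tau-\tau',x,y)\,d\mu(y,\tau')$ satisfies the asserted bound.

Its difference from $\phi$ solves the homogeneous equation for $t<T$ and vanishes for $t<0$. Since $r=r_s$ is a characteristic, each backward cone meets $\{t\ge0\}$ in a compact subset of $\{r>r_s\}$. D'Alembert's formula and iteration show that the difference is zero.
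\end{proof}

\begin{lemma}\label{low}
Let $V$ be a weak solution of \eqref{sys} on $[0,T]$ with initial value $V^{\rm in}$. Suppose that it has bounded support, is uniformly BV in $r$ and Lipschitz in $t$ with values in $L^1$, and that $A\le C\delta$. Put
\[
\cD=\int_0^T\!\!\int_b^\infty\sum_id_i|\partial_rZ_i|,\qquad \cL=\int_0^T\!\!\int_b^\infty r^{-1-\nu}A.
\]
Then, with constants independent of $T$ and of the support,
\begin{gather}
\cL^2\le C\big(\ep+\delta(\cD+\cL)\big)(\ep+\cD+\cL),\label{L1}\\
\sup|\varphi(T)|\le C\big(\ep+\cL+\sup|Z(T)|\big).\label{L2}
\end{gather}
\end{lemma}

\begin{proof}
Write $E=\ep+\delta(\cD+\cL)$ and $E_1=\ep+\cD+\cL$. Derivatives are measures on $(b,\infty)\times(0,T)$. We use Vol'pert's chain rule \cite[Chapter 1]{Daf}, in which the undifferentiated factor of a product is the mean of its one-sided values. The measure
\[
\fm=r^{-1}|\partial_rZ_1|+r^{-2}(|\partial_rZ_2|+A)
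\]
has mass at most $C(\cD+\cL)$. From \eqref{inv}, \eqref{sharp} and \eqref{sys},
\begin{equation}\label{basic}
\begin{gathered}
|V|\le Cr^{-1}A\le C\delta r^{-1},\qquad |\vartheta|\le C\delta\int_r^\infty y^{-3}A\,dy,\qquad \|\vartheta\|_1\le CE,\\
|\partial_rV_1|+|\bar\partial_1V_1|+|\bar\partial_2V_2|+r^{-1}(|V_r|+|V_t|)\le C\fm.
\end{gathered}
\end{equation}

\paragraph{Step 1: the incoming wave.}
In \eqref{Zeq}, the last two terms have mass at most $CE$. The term $\Omega(N_1)_r$ contains $\partial_rV_2$, which is not bounded by $\fm$, so we remove it. Expand
\[
N_1=a_{11}V_1^2+(a_{12}V_1+a_{22}V_2)V_2+O(|V|^3),
\]
with coefficients of order $0$, and put
\[
\Gamma=\frac{\Omega}{2\bar h}(a_{12}V_1+a_{22}V_2)V_2,\qquad Y=Z_1-\Gamma.
\]
Note that $|\Gamma|\le C\delta r^{-1}A$. By \eqref{basic} and $\bar\partial_1V_2=\bar\partial_2V_2-2\bar h\,\partial_rV_2$,
\begin{align*}
\Gamma_t+(\bar c_1\Gamma)_r&=-\Omega(a_{12}V_1+2a_{22}V_2)\partial_rV_2+O(\delta\fm)\\
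&=-\Omega(N_1)_r+O(\delta\fm).
\end{align*}
For $i=2$ we only use $|\Omega(N_2)_r|\le C\delta(r^{-1}|Z_r|+r^{-2}A)$. Thus
\begin{align}
Y_t+(\bar c_1Y)_r&=-P\psi+\mu_1,& \|\mu_1\|_1&\le CE,\label{Y}\\
\partial_tZ_2+(\bar c_2Z_2)_r&=P\psi+\mu_2,& \|r^{-\nu}\mu_2\|_1&\le CE.\label{Z2}
\end{align}

\paragraph{Step 2: the potential in the subsonic region.}
By \eqref{psieq},
\[
\bar\partial_2\psi=\bar h(Y+g),\qquad g=\Gamma+\Omega(\vartheta-N_0)/\bar h,\qquad \|r^{-1}g\|_1\le CE.
\]
Let $\chi(r)$ be a smooth cutoff, equal to $0$ for $r\le r_s+1$ and to $1$ for $r\ge r_s+2$. Solve
\[
\bar\partial_2\psi^\circ=\bar h\chi g,\qquad \psi^\circ|_{t=0}=\chi\psi^{\rm in}.
\]
Then $\psi^\circ=0$ for $r\le r_s+1$, and $\bar c_2\ge c$ elsewhere. Integration along characteristics and \eqref{data} give
\[
\int_0^T|\psi^\circ(r,t)|\,dt\le C\int_b^r|\psi^{\rm in}|+C\int_0^T\!\!\int_b^r|g|\le CrE.
\]
Let $\psi^\flat=e^{-t}(1-\chi)\psi^{\rm in}$ and $\phi=\psi-\psi^\circ-\psi^\flat$. Then
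\[
\bar h^{-1}\bar\partial_2\phi=Y+(1-\chi)g-\bar h^{-1}\bar\partial_2\psi^\flat,
\]
and \eqref{Y} yields
\[
\mathcal W\phi=\mu_1-P\psi^\circ-\mathcal W\psi^\flat+\big((1-\chi)g\big)_t+\big(\bar c_1(1-\chi)g\big)_r.
\]
Each term has mass at most $CE$. For $P\psi^\circ$ this follows from $|P|\le Cr^{-3}$. For $\mathcal W\psi^\flat$ it follows from \eqref{data} and $2\psi_r=Z_1+Z_2$. The last two terms are supported in $r\le r_s+2$; there we use \eqref{basic}, together with $\vartheta_r=S_0$, $\vartheta_t=-\int_r^\infty(S_0)_t$ and $|(S_0)_t|\le C\delta\fm$.

Extend $\phi$ by zero to $t<0$. Since $\phi|_{t=0}=0$, this adds to $\mathcal W\phi$ only a measure on $t=0$ with density $\bar h^{-1}\bar\partial_2\phi$. Its mass is at most $C\ep$ by \eqref{data}. Lemma \ref{linear} now gives
\begin{equation}\label{Psi}
\Psi(r):=\int_0^T|\psi(r,t)|\,dt\le CE\big(r+|\ln(r-r_s)|\big),\qquad r>r_s.
\end{equation}
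In particular, $\int_{r_s}^\infty(|P|+r^{-2-\nu})\Psi\,dr\le CE$.

\paragraph{Step 3: transport estimates.}
Put $\mathcal Y(r)=\int_0^T|Y|\,dt$ and $\mathcal Z(r)=\int_0^T|Z_2|\,dt$. A BV solution of $y_t+(\bar c_iy)_r=\mu$ satisfies $|y|_t+(\bar c_i|y|)_r\le|\mu|$, as one sees by straightening the characteristics. Apply this to \eqref{Y} on $(r,\infty)$, and to \eqref{Z2} on the interval $\Delta_r$ between $r_s$ and $r$. There is no flux of $Z_2$ through $r_s$. So, for almost every $r>b$,
\begin{equation}\label{tr}
\begin{split}
\mathcal Y(r)&\le CE+C\int_r^\infty|P|\Psi,\\
|\bar c_2(r)|\mathcal Z(r)&\le C\ep+\int_{\Delta_r}|P|\Psi+|\mu_2|\big(\Delta_r\times(0,T)\big).
\end{split}
\end{equation}
By \eqref{Psi}, \eqref{Z2} and Fubini's theorem,
\begin{equation}\label{far}
\int_{r_s+1}^\infty r^{-1-\nu}(\mathcal Y+\mathcal Z+r^{-1}\Psi)\,dr\le CE.
\end{equation}

\paragraph{Step 4: the sonic point and the supersonic region.}
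Let $b<r\le r_s+1$ and $\Psi^*(r)=\max_{[r,r_s+1]}\Psi$. By \eqref{tr} and \eqref{Psi},
\[
\mathcal Y\le C(E+\Psi^*),\qquad \mathcal Z\le CE|r-r_s|^{-1}+C\Psi^*.
\]
On a bounded interval the supremum is controlled by the variation and the $L^1$ norm. Hence $\int_0^TA(r,t)\,dt\le C(\cD+\cL)$, which gives $\mathcal Z\le CE_1$ and $\int_0^T|\Gamma|\,dt\le CE$. Combining the two bounds on $\mathcal Z$,
\[
\mathcal Y+\mathcal Z\le C\sqrt{EE_1}\,|r-r_s|^{-1/2}+C\Psi^*.
\]
Since $2\psi_r=Y+\Gamma+Z_2$, we have $|\Psi'|\le\mathcal Y+\mathcal Z+CE$. Also $\Psi(r_s+1)\le CE$. Therefore
\[
\Psi^*(r)\le C\sqrt{EE_1}+C\int_r^{r_s+1}\Psi^*.
\]
By Gronwall's inequality, $\int_b^{r_s+1}(\mathcal Y+\mathcal Z+\Psi)\le C\sqrt{EE_1}$. Adding \eqref{far} and $\|r^{-1-\nu}\Gamma\|_1\le CE$ proves \eqref{L1}.

Finally, $\varphi_t=\vartheta-F_0$ gives $\int_b^{b+1}|\psi(T)|\,dr\le C(\ep+\cL)$. As $|\psi_r|\le|Z|$ and $\Omega\ge cr$, we obtain \eqref{L2}.
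\end{proof}

\section{Global existence and asymptotic stability}\label{S6}

We can now show that the scheme never stops in the limit.

\begin{theorem}\label{main}
Let Assumption \ref{A2} hold and $0<\nu\le1/2$. There are $\ep_0,C>0$ such that, whenever $\|V^{\rm in}\|\le\ep\le\ep_0$, system \eqref{sys} has an entropy solution on $r>b$, $t\ge0$ with initial value $V^{\rm in}$, and
\begin{gather}
\sup_{r>b}r|V(r,t)|+\TV V(t)\le C\ep\qquad\text{for all }t\ge0,\label{M1}\\
\int_0^\infty\!\!\int_b^\infty r^{-\nu}(|V_r|+|V|)\le C\ep,\label{M2}\\
\int_0^\infty\big(\TV V(t)\big)^{1+\nu}dt\le C\ep^{1+\nu},\qquad \lim_{t\to\infty}\TV V(t)=0.\label{M3}
\end{gather}
\end{theorem}

\begin{proof}
Suppose first that $V^{\rm in}$ has bounded support, and take the limit in Lemma \ref{limit}. For any finite $T\le T_*$, the sums of $\Delta t\,L_m$ up to time $\min(T,n_*\Delta t)$ converge to $\cL$. By \eqref{G1}, \eqref{comp} and lower semicontinuity, $\cD\le C(\ep+\cL)$. Then \eqref{L1} gives $\cL^2\le C(\ep+\delta\cL)(\ep+\cL)$. We now fix $\delta$ so small that this implies
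\begin{equation}\label{close}
\cD+\cL\le C\ep.
\end{equation}

If $T_*<\infty$, take $T=T_*$. By \eqref{G1} and \eqref{comp}, $\limsup\TV Z^{n_*}\le C\ep$. The functions $\varphi^{n_*}$ converge uniformly to $\varphi(T_*)$, which is bounded by $C\ep$ because of \eqref{L2}. This contradicts \eqref{stop} if $\ep_0$ is small compared with $\delta$. Hence $T_*=\infty$, the bound \eqref{close} holds with $T=\infty$, and $\TV Z(t)+\sup A(t)\le C\ep$ for all $t$. Since
\begin{equation}\label{back}
|V|\le Cr^{-1}A,\qquad |V_r|\le C(r^{-1}|Z_r|+r^{-2}A),
\end{equation}
we obtain \eqref{M1} and \eqref{M2}.

Regard $D_n\ge0$ as a step function of time. By \eqref{G1}, \eqref{G2} and \eqref{close}, its integral and its variation on any bounded interval are at most $C\ep+o(1)$. A subsequence converges pointwise to a function $D(t)$ whose integral and variation on $[0,\infty)$ are at most $C\ep$. The function $L(t)=\int r^{-1-\nu}A\,dr$ has the same two properties, because $|Z_t|+|\varphi_t|\le C(|Z_r|+A+|\vartheta|)$. Put $D^*=D+L$. By \eqref{comp} and H\"older's inequality,
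\[
\Big(\int r^{-1}|Z_r|\Big)^{1+\nu}\le(\TV Z)^\nu\int r^{-1-\nu}|Z_r|\le C\ep^\nu D(t).
\]
Also $\int r^{-2}A\,dr\le C\min(\ep,L(t))$. So \eqref{back} gives
\begin{equation}\label{Dstar}
\big(\TV V(t)\big)^{1+\nu}\le C\ep^\nu D^*(t),\qquad \int_0^\infty D^*dt+\TV D^*\le C\ep.
\end{equation}
An integrable function of bounded variation tends to zero at infinity. This proves \eqref{M3}.

For general data, $V^{\rm in}$ tends to zero at infinity, so $r^{1+\nu}|V^{\rm in}|\le\ep$. The truncations $V^{\rm in}\mathbf 1_{r<R}$ therefore have norm at most $2\ep$. The corresponding solutions satisfy \eqref{M1}, \eqref{M2} and \eqref{Dstar} uniformly in $R$. By \eqref{sys}, they are uniformly Lipschitz in time with values in $L^1_{\rm loc}$. Apply Helly's theorem to these solutions and to their functions $D^*$. The limit is an entropy solution, and the estimates persist by lower semicontinuity.
\end{proof}

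The change of variables between $V$ and $(\rho-\bar\rho,u-\bar u)$ fixes the origin and has order $0$, as does its inverse. Its derivative in $r$ is therefore $O(r^{-2}|V|)$. Since $\sup|V|\le\TV V$, it preserves all the quantities above up to constants. Moreover, $|V(b+,t)|\le\int_b^{b+1}(|V|+|V_r|)$. We have thus proved the stability of the Bondi flow.

\begin{theorem}\label{thmB}
Let $1\le\gamma<5/3$, $K,M,\rho_\infty>0$, $0<b<r_s$ and $0<\nu\le1/2$. If Assumption \ref{A1} holds with $\ep$ sufficiently small, then \eqref{E1}--\eqref{E3} has a global entropy solution on $r>b$ for which $(\rho-\bar\rho,u-\bar u)$ satisfies \eqref{M1}--\eqref{M3}. In particular, the solution converges to the Bondi flow uniformly and in total variation. The accretion rate $\dot M(t)=-4\pi b^2(\rho u)(b+,t)$ satisfies
\[
\lim_{t\to\infty}\dot M(t)=4\pi J,\qquad \int_0^\infty|\dot M(t)-4\pi J|\,dt\le C\ep.
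\]
\end{theorem}

\section{Accretion onto a Schwarzschild black hole}\label{S7}

We write the Schwarzschild metric in coordinates which are regular at the horizon,
\[
g=-\Big(1-\frac{2M}r\Big)dt^2+\frac{4M}r\,dt\,dr+\Big(1+\frac{2M}r\Big)dr^2+r^2g_{\mathbb S^2}.
\]
The slices $t={\rm const}$ are spacelike, and the $(t,r)$ block has determinant $-1$. A fluid with energy density $\rho$ and four-velocity $u^a$ obeys
\begin{equation}\label{rel}
\nabla_aT^a{}_c=0,\qquad T^a{}_c=(\rho+p)u^au_c+p\,\delta^a_c,\qquad p=\kappa^2\rho,\quad 0<\kappa<1.
\end{equation}
Put $n=\rho^{1/(1+\kappa^2)}$ and $\pi_a=n^{\kappa^2}u_a$. For smooth flows, \eqref{rel} is equivalent to $\nabla_a(nu^a)=0$ and $u^a(d\pi)_{ac}=0$. For radial flows these equations read
\begin{equation}\label{rel2}
\partial_a(r^2nu^a)=0,\qquad \partial_t\pi_r=\partial_r\pi_t,
\end{equation}
where indices now range over $t,r$. We verify Assumption \ref{A2}.

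\paragraph{The steady flow.}
Let $\bar u^r=-y<0$. The steady equations are $r^2\bar ny=J$ and $-\bar u_t=(n_\infty/\bar n)^{\kappa^2}$. Since $\bar u_t^2=1-2M/r+y^2$, they reduce to
\begin{equation}\label{mich}
y^{-2\kappa^2}\big(1-2M/r+y^2\big)=C_Jr^{4\kappa^2},\qquad C_J=(n_\infty/J)^{2\kappa^2}.
\end{equation}
For $r>2M$, put $y=w\sqrt{1-2M/r}$. Then
\[
w^{-2\kappa^2}(1+w^2)=C_Jr^{4\kappa^2}(1-2M/r)^{\kappa^2-1}.
\]
Each side tends to infinity at both ends of its interval. Its only critical point is a nondegenerate minimum, at
\[
w^2=\frac{\kappa^2}{1-\kappa^2}\qquad\text{and}\qquad r_s=\frac{(1+3\kappa^2)M}{2\kappa^2},
\]
respectively. As in Lemma \ref{bondi}, one value of $J$ gives a smooth solution with $w'<0$, $w(2M+)=\infty$ and $w(\infty)=0$. Along it, $y^{2-2\kappa^2}\to C_J(2M)^{4\kappa^2}$ as $r\downarrow2M$.

For $r\le2M$, the left side of \eqref{mich} has positive derivative in $y$ and takes all positive values. So $y$ continues smoothly to all $r>0$. The component
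\[
\bar u^t=\frac{1+(1+2M/r)y^2}{-\bar u_t+2My/r}
\]
is smooth and positive. This is Michel's flow. It has order $0$, by the implicit function theorem for $\bar n$ at $1/r=0$.

\paragraph{The linearization.}
Let $\dot\pi$ be a first order variation of $\pi$. From $nu^a=n^{1-\kappa^2}g^{ac}\pi_c$ and $n^{2\kappa^2}=-g^{ac}\pi_a\pi_c$, the variation of $r^2nu^a$ is $-\mathcal P^{ac}\dot\pi_c$, where
\[
\mathcal P^{ac}=r^2\bar n^{1-\kappa^2}\big((\kappa^{-2}-1)\bar u^a\bar u^c-g^{ac}\big).
\]
We have $\mathcal P^{tt}>0$ and $\det\mathcal P=-\Omega^4$, with $\Omega^2=r^2\bar n^{1-\kappa^2}/\kappa$. So there are functions $\bar h>0$ and $\bar a$ of order $0$ such that
\[
\mathcal P=\frac{\Omega^2}{\bar h}\begin{pmatrix}1&\bar a\\ \bar a&\bar a^2-\bar h^2\end{pmatrix}.
\]
With $v=\dot\pi_r$ and $s=-(\dot\pi_t+\bar a\dot\pi_r)/\bar h$, the linearization of \eqref{rel2} is
\[
(\Omega^2s)_t+\big(\Omega^2(\bar as+\bar hv)\big)_r=0,\qquad v_t+(\bar av+\bar hs)_r=0.
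\]
This is the linear part of \eqref{seq}--\eqref{veq}, with speeds $\bar c_{1,2}=\bar a\mp\bar h$.

These speeds tend to $\mp\kappa$ at infinity. The fluid velocity lies between them, so $\bar c_1<0$. The product $\bar c_1\bar c_2$ is a positive multiple of $(\kappa^{-2}-1)y^2-1+2M/r$. This is positive for $r\le2M$, and since $w'<0$ its only zero is a simple one at $r_s$. Thus part (b) of Assumption \ref{A2} holds.

\paragraph{The nonlinear system.}
The slices are not characteristic, so $\mathbf U=(T^t{}_t,T^t{}_r)$ is a local coordinate on the space of states. In this coordinate, \eqref{rel} is a balance law
\[
\mathbf U_t+\mathbf F(r,\mathbf U)_r=\mathbf G(r,\mathbf U),
\]
with $\mathbf F$ of order $0$ and $\mathbf G$ of order $-1$. Let $\mathbf L(r)$ be the invertible matrix of order $0$ which sends a first order variation of $\mathbf U$ to $(v-s,v+s)$. The affine variable $V=\mathbf L(\mathbf U-\bar{\mathbf U})$ satisfies
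\[
V_t+\big(\mathbf L(\mathbf F-\bar{\mathbf F})\big)_r=\mathbf L'(\mathbf F-\bar{\mathbf F})+\mathbf L(\mathbf G-\bar{\mathbf G}).
\]
Its linear part has just been computed. So this system has the form \eqref{sys}, and part (a) holds.

For frozen $r$, it is the one-dimensional special relativistic Euler system after a linear change of the space-time coordinates. That system is genuinely nonlinear \cite{ST}. The change of coordinates keeps the characteristic directions in state space and acts on the speeds by a M\"obius map. So part (c) holds as well, and Theorem \ref{main} gives our last result.

\begin{theorem}\label{thmM}
Let $0<\kappa<1$, $M,\rho_\infty>0$, $0<\nu\le1/2$ and $0<b<r_s$; the radius $b$ may lie inside the event horizon. If $\|(\rho_0-\bar\rho,\,u_0^r-\bar u^r)\|\le\ep$ with $\ep$ sufficiently small, then \eqref{rel} has a spherically symmetric entropy solution on $r>b$, $t\ge0$ with these data, for which $(\rho-\bar\rho,\,u^r-\bar u^r)$ satisfies \eqref{M1}--\eqref{M3}. In particular, the solution converges to the Michel flow uniformly and in total variation.
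\end{theorem}

\end{document}
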